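# Witten's conjecture on Donaldson and Seiberg–Witten invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Witten's conjecture for closed four-manifolds with $b_1=0$ and odd $b^+\ge3$, without the gluing hypothesis assumed in earlier work. We also prove that the two simple type conditions are equivalent, and that the two invariants determine each other even without simple type. The superconformal simple type conjecture follows as well. The main new tool is an excision theorem for the contribution of bubbling to the $SO(3)$-monopole cobordism.

## 1. Introduction

Call $X$ *standard* if it is a closed, connected, oriented, homology-oriented smooth four-manifold with $b_1=0$ and odd $b^+\ge3$. Put
$$\chi_h=\tfrac14(\chi+\sigma),\qquad c_1^2=2\chi+3\sigma,\qquad c=\chi_h-c_1^2 .$$
For characteristic $K\in H^2(X;\mathbb Z)/\text{torsion}$, put $d(K)=\frac14(K^2-c_1^2)$. Let $SW(K)$ be the sum of the Seiberg–Witten invariants of the spin$^c$ structures with first Chern class $K$. There is only one such structure if $H_1(X;\mathbb Z)=0$.

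Let $D^w$ be the Donaldson invariant, in the conventions of [KM, FL3]. Let $x$ be the point class and $h\in H_2(X;\mathbb R)$. Write
$$S^w_r(h)=\sum_{d(K)=2r}(-1)^{(w^2+K\cdot w)/2}\,SW(K)\,e^{K\cdot h}.$$

Witten [W] conjectured that $X$ has Kronheimer–Mrowka simple type, $D^w((x^2-4)z)=0$ for all $z$, exactly when it has Seiberg–Witten simple type, and that then
$$D^w\big((1+\tfrac x2)e^h\big)=2^{2-c}e^{h^2/2}S^w_0(h).\tag{1}$$

**Previous results.**

- Fintushel and Stern [FS] proved (1) for elliptic surfaces and their blow-ups and rational blow-downs.
- Göttsche, Nakajima and Yoshioka [GNY] proved it for projective surfaces, using Mochizuki's formula [Mo].
- Following Pidstrigatch and Tyurin [PT], Feehan and Leness [FL2, FL3] proved it in low degrees under extra hypotheses.
- In [FL4, FL5, FL6] they derived (1) for all standard manifolds of Seiberg–Witten simple type, together with the superconformal simple type conjecture of Mariño, Moore and Peradze [MMP]. These results assume that local gluing maps parametrize neighbourhoods of all lower-level reducibles. To my knowledge this hypothesis remains unproved. They also do not give the converse implication between the simple type conditions.

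**New results.** The following hold for every standard $X$.

**Theorem A.** *Let $r\ge0$ and suppose $SW(K)=0$ whenever $d(K)>2r$. Then $D^w((x^2-4)^{r+1}z)=0$ for all $w,z$, and*
$$D^w\big((x^2-4)^r(1+\tfrac x2)e^h\big)=2^{2-c+8r}\,e^{h^2/2}\,S^w_r(h).$$

Take $r$ minimal. Since distinct exponentials are linearly independent, we obtain:

**Corollary (Witten's conjecture).** *$X$ has Kronheimer–Mrowka simple type if and only if $SW(K)=0$ for all $K$ with $d(K)>0$. In that case (1) holds and the basic classes coincide.*

**Theorem B.** *Let $X,X'$ be standard, not necessarily of simple type. An isometry of their intersection lattices identifies their Donaldson invariants if and only if it identifies their functions $SW$.*

**Theorem C.** *For $r$ as in Theorem A and $w$ an integral lift of $w_2(X)$, the series $S^w_r$ vanishes at $h=0$ to order at least $c-12r-2$.*

For $r=0$, Theorem C is the conjecture of [MMP]. A nonzero sum of $2b$ exponentials vanishes to order at most $2b-1$. So a manifold of simple type with $b\ge1$ basic classes up to sign satisfies $c_1^2\ge\chi_h-2b-1$, as Fintushel and Stern conjectured (see [FL5]).

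For $r>0$, Theorem A is the leading term of the relation predicted by Moore and Witten [MW]. We do not decide whether every standard manifold has simple type.

**Method.** We never describe a neighbourhood of a reducible with bubbles. Instead we add a field that fixes the gauge away from the bubbles, and define each contribution by equivariant localization. This needs only compactness and transversality (§3). Since $\ell$ bubbles cannot meet $\ell+1$ disjoint regions, the contribution satisfies an excision identity, which forces a universal product formula (§§4–5). Rational surfaces and K3 determine enough of this formula (§6), and a trace argument in a cubic field finishes the proof (§7).

Several ideas are adapted from elsewhere: the Laplacian gauge [VW], virtual classes in Čech cohomology [P], the rotation trick for excision [B], universality through cobordism [EGL], and blow-up equations [NY, GNY]. The elliptic curve of §6 is the one in [GNY].

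## 2. What we use about $SO(3)$ monopoles

Here $X$ is connected, $b_1=0$, and $b^+\ge1$ is odd. Fix $w,\Lambda\in H^2(X;\mathbb Z)$ such that $K_0=w-\Lambda$ lifts $w_2(X)$ and **$w$ is odd on some spherical class**. The second condition excludes flat connections.

Let $W$ be a spin$^c$ bundle and $E$ a Hermitian rank-two bundle with $c_1(W^+)+c_1(E)=\Lambda$. Put $\kappa=-\frac14p_1(\mathfrak{su}(E))$. The equations, for a connection $A$ with fixed determinant and $\Phi\in\Gamma(W^+\otimes E)$, are
$$F_A^+=\tau(\Phi\Phi^*)_{00},\qquad D_A\Phi=0.$$
Here $F_A$ is the trace-free curvature, $\tau$ is close to the identity, and $D_A$ includes a zeroth-order perturbation.

The circle of scalars modulo $\pm1$ acts on solutions. Denote the generator of its equivariant cohomology by $2m$. Give $m,h,x$ degrees $1,1,2$, and put
$$n(\delta)=\tfrac14(\Lambda^2+c+4\chi_h-\delta),\qquad \delta_\kappa=4\kappa-3\chi_h,\qquad \varepsilon(K)=(-1)^{(K_0+K)^2/4}.$$
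The following facts hold for generic parameters. None depends on the gluing hypothesis.

**(M1)** ([FL1], [F], [FL2, §§2–3].) The space $\bar M$ of ideal monopoles is compact. Its fixed set consists of the ideal anti-self-dual connections and the disjoint sets
$$F_{\mathfrak s}=M_{\mathfrak s}\times\operatorname{Sym}^\ell X,\qquad \ell=\kappa+\tfrac14(K-\Lambda)^2\ge0,\quad K=c_1(\mathfrak s).$$
Each $M_{\mathfrak s}$ is a regular Seiberg–Witten moduli space without zero spinors. If $b^+=1$, its chamber is given by the sign of $(K-\Lambda)\cdot\omega$, where $\omega$ is the period point. Off the fixed set, the action is free and every level is regular. The top level has dimension $2\delta_\kappa+2n(\delta_\kappa)$.

**(M2)** ([FL3, §§3.2–3.3].) Let $z$ be a monomial of degree $\delta$ in surfaces and points, and suppose $j=\delta_\kappa+n(\delta_\kappa)-1-\delta\ge0$. Each factor of $\mu(z)(2m)^j$ has a geometric representative $\mathcal V$, defined by restriction to a neighbourhood $\nu$ of a surface or point. In the top level of the free quotient these meet in a one-manifold $\mathcal C$. By the dimension count there, no lower-level point of the free quotient satisfies, for every factor, the condition "lies on $\mathcal V$ or has an ideal point in $\bar\nu$".

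**(M3)** ([FL3, Lemmas 2.6 and 2.9, Proposition 3.29, §3.5].) Let $N_{\mathfrak s}$ be the intersection number of $\mathcal C$ with the boundary of a small invariant neighbourhood of $F_{\mathfrak s}$. Use the orientation given by $M_{\mathfrak s}$ and the complex normal directions. Counting the ends of $\mathcal C$ gives
$$\sum_{\mathfrak s}\varepsilon(K)N_{\mathfrak s}=\begin{cases}-2^{n(\delta)-1}D^w(z)&\text{if }\delta_\kappa=\delta,\\0&\text{if }\delta_\kappa<\delta.\end{cases}$$
The sum also vanishes if $\bar M$ contains no ideal anti-self-dual connection.

We also use standard facts about $SW$ (see [N]): the blow-up and wall-crossing formulas, vanishing for positive scalar curvature, the invariants of K3, and $SW(-K)=(-1)^{\chi_h}SW(K)$.

## 3. Framed monopoles

In §§3–4, $X$ is any closed oriented Riemannian four-manifold, possibly disconnected. It carries a spin$^c$ bundle $W$ and a line bundle $L$, both with connections. Cohomology is rational Čech cohomology.

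### 3.1 The equations

Put $E_0=\mathbb C\oplus L$. A *background* is a diagonal connection $A_0$ on $E_0$ with the given determinant, together with a spinor $\Phi_0=(\Psi,0)$. It need not solve any equation.

Let $\det E=L$. Let $\mathbb W\subset\operatorname{Hom}(E_0,E)$ be the bundle of real multiples of special unitary maps. Restriction to the first summand of $E_0$ makes $\mathbb W$ a complex rank-two bundle. The connections $A_0$ and $A$ induce a connection $\nabla$ on it.

A *framed monopole* is a triple $(A,\Phi,\Theta)$, with $\Theta\in\Gamma(\mathbb W)$ not identically zero on any component, such that
$$F_A^+-\tau(\Phi\Phi^*)_{00}=\Theta\eta\Theta^*,\qquad D_A\Phi=\Theta\zeta,\qquad\nabla^*\nabla\Theta=\Theta\gamma.\tag{2}$$
The *source* $\varsigma=(\eta,\zeta,\gamma)$ is a given smooth section of
$$(\Lambda^+\otimes\mathfrak{su}(E_0))\oplus(W^-\otimes E_0)\oplus(\mathbb R\oplus\mathfrak{su}(E_0)).$$
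The determinant-one gauge group of $E$ acts freely on such triples.

Where $\Theta\ne0$, there is a unique gauge in which $E=E_0$ and $\Theta=\rho\cdot1$ with $\rho>0$. Put $v=(A-A_0,\Phi-\Phi_0,\rho-1)$. After division by $\rho^2,\rho,\rho$, the equations read $\mathcal F(v)=\varsigma$. The background solves them with source $\varsigma_0=\mathcal F(0)$.

The linearization $\mathcal L$ of $\mathcal F$ at $0$ is elliptic: the third equation supplies the Coulomb condition on $A$ and the Laplacian on $\rho$. The gauge-invariant expression
$$\bar v=\big(\operatorname{skew}(\Theta^*\nabla\Theta),\ \Theta^*\Phi-\Phi_0,\ \tfrac12(|\Theta|^2-1)\big)$$
is defined everywhere and agrees with $v$ to first order.

A *problem* is the system (2), with all data depending smoothly on a point of a finite-dimensional manifold $B$, together with an equation $g=0$. Here $g$ takes values in a vector bundle on $B$. It depends smoothly on the parameter and on finitely many pairings of $\bar v$ with smooth sections.

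We also allow two modifications.

- *Linearization on a compact set $R$.* Admit only configurations with $\Theta\neq0$ and no ideal point on $R$. For a cutoff $\varphi$ supported in the interior of $R$, replace $\mathcal F(v)$ by $(1-\varphi)\mathcal F(v)+\varphi(\varsigma_0+\mathcal Lv)$, and $\bar v$ by $(1-\varphi)\bar v+\varphi v$.
- *Auxiliary fields.* These obey a linear elliptic equation with a source. They may enter $g$, and are otherwise coupled to $v$ only where $\varphi=1$.

An *ideal solution of charge $\ell$* is a solution with $c_2(E)=\ell-j$, modulo gauge, together with a point of $\operatorname{Sym}^jX$. Let $\mathcal M$ be the space of these. It has the Uhlenbeck topology: smooth convergence away from the limiting ideal points, and weak convergence of energy measures.

**Lemma 1.** *(a) $\mathcal M$ is locally compact and metrizable. As the source and $g$ vary, these spaces form a locally proper family. The map $\bar v$ is continuous into $L^1$.*

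*(b) The equations are Fredholm modulo gauge. If the index at the top level is $n$, the index at level $j$ is $n-6j$. Variations of the source and of $g$ span the cokernel at every solution.*

*Proof.* (a) Take a sequence of solutions whose parameters and sources converge, with $\Phi$, $\Theta$ and the auxiliary fields bounded in $L^2$.

Kato's inequality gives $\Delta|\Theta|\le C|\Theta|$. So $\Theta$ is bounded in $L^\infty$ by Moser iteration, and $\nabla\Theta$ is bounded in $L^2$.

Next pair the Weitzenböck formula with $\varphi^2|\Phi|^{2k}\Phi$, for a cutoff $\varphi$, and integrate the term $D_A^*D_A\Phi$ by parts. The quartic term has the favourable sign, the other curvature terms are bounded, and $|D_A\Phi|\le C$. This gives the Moser inequalities for $1+|\Phi|$, with constants independent of $A$. Hence $\Phi$ and $F_A^+$ are bounded in $L^\infty$, and the energy is bounded by the Chern–Weil formula.

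By [U1] and bootstrapping, a subsequence converges smoothly away from finitely many points. The limit connection extends over these in $L^2_1$ by [U2]. The bounded fields $\Phi,\Theta$ extend as weak solutions, and the limit is smooth by regularity in Coulomb gauge. Since $F_A^+$ does not concentrate, the energy lost at each point is $8\pi^2$ times the drop in $c_2$.

The $L^\infty$ bounds show that the $L^2$ norms of $\Phi$ and $\Theta$ are continuous, so bounds on them define neighbourhoods. Also $\bar v$ is bounded in $L^2$ and converges almost everywhere, hence in $L^1$.

If the equations are linearized on $R$, shrink the neighbourhood by imposing a $C^2$ bound on $v$ and a positive lower bound on $\rho$ on a slightly larger set. There the system is uniformly elliptic and interior estimates apply. Elsewhere the preceding local estimates apply.

(b) Up to compact and triangular terms, the linearization is the sum of the anti-self-duality operator, the Dirac operator and $\nabla^*\nabla$. A unit of charge changes their real indices by $8$, $-2$ and $0$. A cokernel element orthogonal to all variations vanishes wherever $\Theta\ne0$. That set is dense, by Aronszajn's unique continuation theorem applied to the third equation. ∎

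The last two operators are complex linear. By Donaldson [D], the determinant line is therefore orientable, and grafting standard instantons transfers an orientation from charge $0$ to charge $\ell$. We always orient in this way, starting from an orientation at the background.

### 3.2 Integration

**Lemma 2.** *For an oriented problem of index $n$, and an open subset $\mathcal M$ of its space of ideal solutions, there is a functional $\int:H^n_c(\mathcal M)\to\mathbb Q$ with the following properties.*

1. *It is compatible with open inclusions. If all levels are regular, it is the ordinary integral over the top level.*
2. *It is invariant under homotopies of problems, for classes compactly supported over the homotopy.*
3. *Restricting to a closed cooriented submanifold $B'\subset B$ amounts to multiplying by its Thom class. In particular, imposing an equation $g=0$ amounts to multiplying by $g^*\mathrm{Th}$.*
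4. *It is multiplicative for products of problems.*

*Proof.* By Lemma 1(a) and the continuity of Čech cohomology, a compactly supported class extends to the solution spaces of all sufficiently small perturbations of $(\varsigma,g)$. The extension is unique as a germ.

By Lemma 1(b) and the Sard–Smale theorem, a generic perturbation makes every level regular. The top level is then an oriented $n$-manifold. Level $j\ge1$ is a union of manifolds of dimension at most $n-6j+4j$. So the lower levels form a closed set of covering dimension at most $n-2$. Thus $H^n_c$ of the whole space equals $H^n_c$ of the top level, and we integrate there.

Over a generic path of perturbations, the lower levels have dimension at most $n-1$. An $n$-dimensional class therefore still lifts to a class compactly supported in the top level. Stokes' theorem gives independence of choices, and property 2. Properties 1 and 4 are immediate.

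For property 3, choose the perturbation generic over both $B$ and $B'$. The integrand vanishes on the lower levels over $B'$ for dimension reasons. By continuity it vanishes on the lower levels over a small closed tubular neighbourhood of $B'$. There it lifts to the top level, where the assertion is classical. For the last statement, introduce a parameter $y'$ and the equation $g=y'$, and restrict to $y'=0$. ∎

### 3.3 Localization

Let $\mathbb T$ be the torus of matrices $t=\operatorname{diag}(t_1,t_2)$. Write $t=\lambda k$ with $\lambda$ scalar and $\det k=1$. Then
$$t\cdot(A,\Phi,\Theta)=(A,\lambda\Phi,\Theta k^{-1})$$
is well defined modulo gauge. On $v$ and on sources it is the action induced from $E_0$.

Let $U$ and $2m$ be the weights of $t_1$ and $t_1t_2$, and put $a=m-U$. The characters $t_2$ and $t_2/t_1$ have weights $m+a$ and $2a$. Put $S=\{t_1=1\}$ and $\mathbb K=\mathbb Q[m^{\pm1}][[U]]$.

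For an equivariant problem, apply Lemma 2 to $(\mathcal M\times S^{2k-1}\times S^{2k-1})/\mathbb T$ for large $k$. By property 3 this defines a $\mathbb Q[m,U]$-linear integral on $H^*_{\mathbb T,c}(\mathcal M)$, again with properties 1–4.

By the localization theorem [AP, Ch. 3], restriction to the $S$-fixed set is an isomorphism once we invert the weights that are nonzero on $S$. These weights are units in $\mathbb K$. So each open and closed invariant part $F$ of the $S$-fixed set has a *localized integral*
$$\textstyle\int_F:H^*_{\mathbb T,c}(F)\to\mathbb K .$$

We need one variant. Let $\tilde P\to P$ be a circle bundle over a closed oriented manifold, on which $\mathbb T$ acts through $t_1$. For a problem over $\tilde P$, we first divide by the free action of $\{t_1t_2=1\}$ and then use the residual circle. The localized integral then lies in $\mathbb Q[m^{\pm1}]$, and $U$ becomes the Chern class of the line bundle associated with $t_1$.

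For a product $\tilde P\times\mathcal M$, the answer is the integral over $P$ of the answer for $\mathcal M$. This follows from property 3, by embedding $\tilde P\times S^{2k-1}$ equivariantly in a product of spheres.

## 4. Excision and universality

### 4.1 The local invariant

Consider an equivariant family of backgrounds over a base $B_0$ on which $S$ acts trivially. Call the parts of $S$-weight $0$ and $1$ *neutral* and *charged*.

A *stabilization* consists of equivariant bundles $Y,Y'$ on $B_0$ with these weights, a linear map $\iota$ from $Y$ to sources, and a linear map $g(\bar v,y)\in Y'$, both equivariant. We require the neutral part of
$$(v,y)\longmapsto(\mathcal Lv-\iota y,\ g(v,y))\tag{3}$$
to be invertible. The charged part is complex linear; let $\mathcal I$ be its equivariant index.

Stabilizations exist over compact bases: choose $\iota$ so that $\mathcal L-\iota$ is onto, and let $g$ be orthogonal projection to its kernel.

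A stabilization defines a problem with parameter space $Y$, source $\varsigma_0+\iota y$, and equation $g=0$. We orient it using $B_0$, the neutral isomorphism and the charged complex structure.

**Lemma 3.** *The set $F=B_0\times\operatorname{Sym}^\ell X$ of backgrounds with $\ell$ ideal points is open and closed in the $S$-fixed set.*

*Proof.* It is clearly closed. Suppose fixed solutions converge to a point of $F$. Their connections are reducible, so their curvatures are closed two-forms, bounded in $L^2$, with uniformly bounded self-dual parts. Elliptic estimates bound these forms locally in every $L^p$.

So no energy concentrates. The solutions eventually have $\ell$ ideal points, and their fields converge smoothly everywhere. The pairs $(v,y)$ are then small and neutral, and they vanish by the inverse function theorem. ∎

Put $J(\gamma)=\int_F\operatorname{eu}(\mathcal I)\,\gamma$, where $\operatorname{eu}$ is the equivariant Euler class.

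**Lemma 4.** *$J$ is independent of the stabilization. It is invariant under homotopies of the backgrounds, the metric and the other data.*

*Proof.* Adding a summand $Y_1$ to $Y$, together with the equation $y_1=0$, changes nothing. So we may assume that two stabilizations have the same $(Y,\iota)$.

Dropping the charged components of $g$ divides the localized integrand by their Euler class, by property 3. It multiplies $\operatorname{eu}(\mathcal I)$ by the same class. So we may drop them.

The two remaining maps $g$ restrict to isomorphisms on the neutral kernel of $\mathcal L-\iota$. Identify their targets by these isomorphisms, join the maps by a straight line, and apply property 2. For a homotopy of the data, choose one stabilization over the whole homotopy. ∎

For $B_0$ a point and $\Phi_0=0$, write $J=Z_\ell$. This is a map
$$Z_\ell:H^*(\operatorname{Sym}^\ell X)\to\mathbb K$$
that lowers complex degree by $3\ell$, and $Z_0=1$.

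Any family over $\tilde P$ can be contracted linearly to a constant background with $\Phi_0=0$. So for any such family, Lemma 4 and §3.3 give
$$\int_F\gamma=\int_P\operatorname{eu}(\mathcal I)^{-1}Z_\ell(\gamma),\qquad \gamma\in H^*(\operatorname{Sym}^\ell X)[m,U].\tag{4}$$

For a class $\Sigma\in H^*(X)$, let $\Sigma^{(\ell)}$ be the class on $\operatorname{Sym}^\ell X$ that pulls back to $\sum_i\mathrm{pr}_i^*\Sigma$. We identify homology and cohomology by Poincaré duality.

A *structure* on $X$ consists of $W$, $L$, and maps to Eilenberg–Mac Lane spaces representing classes $h\in H^2(X;\mathbb Z)$ and $p\in H^4(X;\mathbb Z)$. Define
$$Z(X)=\sum_\ell q^\ell Z_\ell(X),\qquad Z_\ell(X)=Z_\ell\big(\exp(h^{(\ell)}+p^{(\ell)})\big).$$
By property 4, $Z(X\sqcup X')=Z(X)Z(X')$.

### 4.2 The excision theorem

An *$n$-cube* consists of a compact structured manifold $X_c$ with boundary $Y_1\sqcup\dots\sqcup Y_n$, and two structured fillings $R_i^\pm$ of each $Y_i$. The pieces may be disconnected or empty. For $\epsilon\in\{\pm1\}^n$, let $X_\epsilon=X_c\cup\bigcup_iR_i^{\epsilon_i}$.

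**Theorem 5.** *If $n>\ell$, then $\sum_\epsilon\epsilon_1\cdots\epsilon_n\,Z_\ell(X_\epsilon)=0$.*

*Proof.* Let $\hat X$ be the union of $X_c$ with all $2n$ fillings. Choose the geometric data so that they agree near each $Y_i$, with $\Phi_0=0$. Let $C_i\subset X_c$ be disjoint closed collars of the $Y_i$, and put $\hat R_i=C_i\cup R_i^+\cup R_i^-$.

**Step 1: a problem over $\mathbb R^n$.** Take a second copy of $X_c$, carrying an auxiliary field $v'$ governed by $\mathcal L$. For $s\in\mathbb R^n$, treat the $i$-th end as follows.

- If $\pm s_i\ge\frac12$, attach $R_i^\pm$ to the first copy and $R_i^\mp$ to the second. Linearize the equations of the first copy by a cutoff supported in the interior of $C_i\cup R_i^\pm$. The cutoff is zero for $|s_i|\ge1$. By $|s_i|=\frac12$ it equals $1$ on a neighbourhood of $R_i^\pm$.
- If $|s_i|\le\frac12$, keep that cutoff on $C_i$, and let both fillings carry linear fields $v^\pm$. Match the fields near $Y_i$ by
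$$v^+=v\cos\theta-v'\sin\theta,\qquad v^-=v\sin\theta+v'\cos\theta .$$
Here $\theta$ runs from $0$ at $s_i=\frac12$ to $\pi/2$ at $s_i=-\frac12$.

A constant rotation commutes with $\mathcal L\oplus\mathcal L$, so the matching defines an elliptic system. At $\theta=\pi/2$ it reads $v^-=v$, $v^+=-v'$. Changing the sign of $v^+$ joins it to the first case. We take all interpolations constant near their endpoints.

Whenever $|s_i|\le1$, admit only configurations with $\Theta\ne0$ and no ideal point in $\hat R_i$. This is an open condition on the pair consisting of $s$ and the configuration. Choose a stabilization for which (3) is invertible for all $s$, and which is locally independent of $s_i$ for $|s_i|\ge1$.

This family is oriented by the rule of §3.1. To see this, fix the set of indices $i$ for which the gauge is fixed on $\hat R_i$, and the signs of the other $s_i$. Contract $v$ on those regions, contract the auxiliary fields, and move $s$ to a point $2\epsilon$. By [D], the determinant line is orientable on this chart. Each component of the chart near the backgrounds contains a background with instantons grafted outside those regions, because components are classified by relative Chern numbers. The grafting isomorphism is continuous in $s$ and does not depend on the chart. So the orientations it prescribes agree on overlaps.

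Lemmas 1–3 therefore give a localized integral on
$$\mathbf F=\{(s,\mathbf x):\ \mathbf x\in\operatorname{Sym}^\ell X_{\operatorname{sign}s},\ \ \mathbf x\cap\hat R_i=\varnothing\text{ if }|s_i|\le1\}\subset\mathbb R^n\times\operatorname{Sym}^\ell\hat X .$$
The choice of $\operatorname{sign}0$ is immaterial. The class $\gamma=\exp(h^{(\ell)}+p^{(\ell)})$ is defined on all of $\operatorname{Sym}^\ell\hat X$.

Over $s=2\epsilon$, the problem is that of $X_\epsilon$ together with a linear problem on $X_{-\epsilon}$. By the proof of Lemma 4 we may stabilize these separately, so that the linear one is a single regular point. The integral of $\gamma$ over this fibre is therefore $Z_\ell(X_\epsilon)$.

**Step 2: the alternating sum of fibres is null.** Choose continuous $\varphi_i:\hat X\to[0,1]$ with disjoint supports, equal to $1$ near $\hat R_i$. Define $H:\mathbf F\to\mathbb R^n$ by
$$H_i(s,\mathbf x)=s_i^2-f_i(\mathbf x),\qquad f_i(\mathbf x)=2\sum_{y\in\mathbf x}\varphi_i(y).$$
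Consider the segment of points $(t,\dots,t)$ with $-\frac12\le t\le4$. On the closure of its preimage, $s$ is bounded. There $|s_i|\le1$ forces $f_i\le\frac32$, which keeps $\mathbf x$ away from $\hat R_i$. So the preimage is compact, and the point classes at the two ends pull back to the same element of $H^n_c(\mathbf F)$.

At $t=-\frac12$, every $f_i$ would be positive. This is impossible for $\ell<n$ points, so the class is zero.

At $t=4$, every $|s_i|\ge2$. This remains true as we scale the $f_i$ to zero. So the class is dual to $\sum_\epsilon\epsilon_1\cdots\epsilon_n\{s=2\epsilon\}$.

Multiply by $\gamma$, integrate, and apply property 3. ∎

### 4.3 Universality

Put $K=c_1(W^+)$ and $\Lambda=K+c_1(L)$.

**Theorem 6.** *$\log Z(X)$ is a linear combination of*
$$\chi,\quad\sigma,\quad K^2,\quad K\cdot\Lambda,\quad\Lambda^2,\quad K\cdot h,\quad\Lambda\cdot h,\quad h^2,\quad\textstyle\int_Xp,$$
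*with coefficients in $q\mathbb K[[q]]$ independent of $X$.*

*Proof.* Say that an invariant has *order at most $k$* if its alternating sum over every $(k+1)$-cube is zero. Equivalently, on every cube it is a polynomial of degree at most $k$ in $\epsilon$. Orders add under products. So the coefficient $I$ of $q^\ell$ in $\log Z$ has order at most $\ell$. It is also additive under disjoint union.

Suppose $I$ has order at most $k$, with $k\ge2$. Its alternating sum over a $k$-cube is then independent of $X_c$. Indeed, two choices of $X_c$ are the last pair of fillings of a $(k+1)$-cube whose common part is $\bigsqcup Y_i\times[0,1]$.

Replace $X_c$ by $k$ disjoint copies of itself, where the $i$-th copy has every boundary except $Y_i$ filled in. By additivity, $I(X_\epsilon)$ becomes a sum of functions of one $\epsilon_i$ each, so the alternating sum is zero. By descending induction, $I$ has order at most one.

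Now decompose a structured bordism into handles. The structure is trivial over each handle. Since $I$ has order at most one, a handle of index $k$ changes $I$ by a constant $I_k$. We have $I_0=I(S^4)$, and cancelling pairs give $I_k+I_{k+1}=0$. The same handle changes $\chi$ by $2(-1)^k$.

Hence $I-\frac12I(S^4)\chi$ is an additive bordism invariant with values in a rational vector space. It is therefore a linear combination of characteristic numbers, and these are the remaining eight numbers listed. ∎

## 5. The cobordism formula

Return to the setting of §2, and put $\xi=K-\Lambda$. On $\operatorname{Sym}^\ell X$, define
$$\mu(h)=a\,\xi\cdot h+h^{(\ell)},\qquad\mu(x)=-a^2+x^{(\ell)}.\tag{5}$$

**Proposition 7.** *In the situation of (M2),*
$$\frac{N_{\mathfrak s}}{(2m)^{j+1}}=SW(\mathfrak s)\,[U^{d(K)/2}]\ (2a)^{\xi^2+2\chi_h}(m+a)^{-((K-2\Lambda)^2-\sigma)/8}\,Z_\ell(\mu(z)).$$

*Proof.* Put $P=M_{\mathfrak s}$ and $F=F_{\mathfrak s}$. Take $W$ from $\mathfrak s$, so that $c_1(L)=-\xi$. Let $\tilde P$ be the circle bundle of Seiberg–Witten solutions in Coulomb gauge. It is a family of backgrounds with $\varsigma_0=0$, and $\int_PU^{d(K)/2}=SW(\mathfrak s)$.

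**Step 1: framing the actual moduli space.** Use the sources $(0,0,\lambda)$, where $\lambda\in\mathbb C$ is a constant diagonal element of $\mathbb R\oplus\mathfrak{su}(E_0)$. Let
$$g_0=\Big(\int_X(|\Theta|^2-1),\ \operatorname{Im}\langle\Theta^*\Phi,\Phi_0\rangle_{L^2}\Big),$$
and let $g_1$ be the orthogonal projection of $\bar v$ to the horizontal tangent space of $\tilde P$.

Since $P$ is regular, the neutral part of $\mathcal L-\iota$ is onto. Its kernel consists of $T\tilde P$ and the constant changes of $\rho$. So $(g_0,g_1)$ defines a stabilization.

The charged part is homotopic to the sum of the anti-self-duality operator on $L$ and the Dirac operator on $W\otimes L$. The index theorem gives
$$\operatorname{eu}(\mathcal I)=(2a)^{-\xi^2-2\chi_h}(m+a)^{((K-2\Lambda)^2-\sigma)/8}.$$
By (4), it remains to prove that $\int_F\gamma=N_{\mathfrak s}/2m$ for $\gamma=\mu(z)(2m)^j$.

For these sources, (2) says that $(A,\Phi)$ is an $SO(3)$ monopole and $\Theta$ is an eigensection of $\nabla^*\nabla$. At the background the lowest eigenvalue is $0$. It is simple over $\mathbb C$, because $L$ has no parallel section.

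The eigenvalues are continuous under Uhlenbeck convergence. Upper semicontinuity follows from min–max, since sections vanishing near finitely many points are dense in $L^2_1$. Lower semicontinuity holds because orthonormal eigensections with bounded eigenvalues are uniformly bounded, and so subconverge to orthonormal eigensections.

Near $F$ the lowest eigenspace is thus a continuously varying complex line. The equation $g_0=0$ selects one vector in it near the background. So if $g_1$ is omitted, the framed solution space near $F$ is an open subset of $\bar M\times P$. By (M1) and the simplicity of the eigenvalue, it is regular off the fixed set.

Let $O\subset\bar M$ be a small invariant neighbourhood of $F$, with an invariant retraction $\pi:O\to F$. Use the bundle over $O$ of small discs in $P$ centred at the $P$-component of $\pi$.

Over $(b',\mathbf x)\in F$, the map $g_1$ sends $b$ to $b'-b$ to first order. Since $\dim P$ is even, it has degree one on the disc. This persists over $O$ after shrinking. So $g_1^*\mathrm{Th}$ has fibre integral $1$. By properties 1 and 3, integrals of classes supported in the free part of $O$ are ordinary integrals there. The orientation is that of (M3), since both come from $P$ and the complex normal directions by grafting instantons.

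**Step 2: the $\mu$-classes.** On $O\times X$, away from ideal points, $\mathbb W$ is an equivariant bundle with invariant section $\Theta$ and $c_1(\mathbb W)=2a-\xi$. So the universal class is
$$-\tfrac14p_1=c_2(\mathbb W)-\tfrac14(2a-\xi)^2 .$$
Let $O^*$ be the free quotient of $O\setminus F$. Let $\Sigma$ be one of the surfaces or points, with neighbourhood $\nu$. Let $O_\Sigma\subset O^*$ be the set with no ideal point in $\bar\nu$. We claim that
$$c_2(\mathbb W)/\Sigma=\pi^*\Sigma^{(\ell)}\quad\text{on }O_\Sigma.\tag{6}$$

Cover $\operatorname{Sym}^\ell X$ by finitely many open sets $G_i$. Choose them so that the configurations in $\bar G_i$ lie in the interior of a disjoint union $D_i$ of small closed convex balls. For $y\in O$, let $D(y)$ be the intersection of those $D_i$ for which the configuration of $\pi(y)$ lies in $G_i$. These sets are the fibres of a closed set $\mathcal D\subset O\times X$. Each is a finite disjoint union of compact convex sets.

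Shrink $O$. By Uhlenbeck convergence and the Chern–Weil formula, $\Theta$ is then nonzero outside $\mathcal D$. Moreover, on any component of $D(y)$ without ideal points, its Euler number equals the multiplicity of $\pi(y)$.

Remove from $O_\Sigma\times\nu$ the components of the sets $D(y)$ that are not contained in $\nu$. The result $\Omega$ is an open neighbourhood of $O_\Sigma\times\Sigma$. Let $f:\mathcal D\cap\Omega\to O_\Sigma$ be the projection. Its fibres are compact with acyclic components, so Verdier duality gives
$$H^4(\Omega,\Omega\setminus\mathcal D)=\operatorname{Hom}(Rf_!\mathbb Q,\mathbb Q)=\operatorname{Hom}(f_!\mathbb Q,\mathbb Q).$$
A class in this group is thus determined by its multiplicities on the components of the fibres. The Euler class of $(\mathbb W,\Theta)$ and the incidence class pulled back from $\operatorname{Sym}^\ell X\times X$ have the same multiplicities. This proves (6).

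So each class (5), pulled back by $\pi$, is dual on $O_\Sigma$ to its representative $\mathcal V$. By Mayer–Vietoris, it lifts to $H^*(O^*,O_\Sigma\setminus\mathcal V)$ so as to restrict to the Thom class on $O_\Sigma$. The same holds for $2m$. By (M2), the product of these lifts is supported on $\mathcal C$ and is its Thom class. Hence $N_{\mathfrak s}$ is the value of $\gamma$ on the link of $F$.

**Step 3: the residue.** Take a compact invariant neighbourhood of $F$ in $O$. Let $\varphi$ be an invariant cutoff on it, equal to $1$ near $F$ and $0$ near the boundary. Choose an equivariant map $f$ to $\mathbb C^k$, with weight $2m$, such that $|f|=1$ wherever $\varphi<1$.

The class $\gamma\,f^*\mathrm{Th}$ has compact support and restricts to $(2m)^k\gamma$ on $F$. So $2m\int_F\gamma$ is its integral over the Borel approximation formed with $S^{2k-1}$.

On that approximation, $f$ is homotopic relative to the boundary to $(1-\varphi)f-\varphi y$, where $y\in S^{2k-1}$. The zero set of this section is $\{\varphi=\frac12,\ y=f\}$, which is the link of $F$ in the free quotient. By Steps 1 and 2 the integral is $N_{\mathfrak s}$. The sign is fixed by the model case $O=\mathbb C$. ∎

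Let $G(z)$ be the sum, over $\mathfrak s$ and $\ell\ge0$, of $\varepsilon(K)q^{\ell-\xi^2/4}$ times the right side of Proposition 7. That expression makes sense for every $\ell$. Give $U$ degree $1$ and $q$ degree $3$.

Substitute $K^2=c_1^2+4d(K)$ and $\sigma=c_1^2-8\chi_h$, and apply Theorem 6. This gives
$$G(e^{h+px})=\sum_K\varepsilon(K)SW(K)\,[U^0]\ Q^{-d(K)/2}N^{-c_1^2}R^{\chi_h}C^{-\Lambda^2}V^{-K\cdot\Lambda}\,e^{\alpha K\cdot h+\beta\Lambda\cdot h+Th^2/2-up}\tag{7}$$
for universal homogeneous series $Q,N,R,C,V,\alpha,\beta,T,u$.

Put $y=q^{1/4}/2a$, and write $\doteq$ for equality up to a degree-zero factor in $1+q\mathbb K[[q]]$. Then
$$Q\doteq U(m+a)y^8,\quad N\doteq y,\quad R\doteq\frac{4a^2}{m+a},\quad C\doteq y(m+a)^{1/2},\quad V\doteq y^{-2}(m+a)^{-1/2}.$$
The series $\alpha,\beta,T,u$ have degrees $1,1,2,2$. Modulo $q$ they equal $a,-a,0,a^2$.

The coefficient of $q^\kappa$ in $G(z)$ is a multiple of $m^{\delta-\delta_\kappa-n(\delta_\kappa)}$. So (M3) and Proposition 7 give the following.

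**Proposition 8.** *(a) If there are no ideal anti-self-dual connections of charge $\kappa$, the coefficient of $q^\kappa$ in $G(z)$ is a polynomial in $m$.*

*(b) If $b^+>1$ and $z$ has degree $\delta$ with $n(\delta)>0$, then at $q=1$, as a Laurent series in $1/m$,*
$$G(z)=\text{polynomial}-\tfrac12D^w(z)\,m^{-n(\delta)}+o(m^{-n(\delta)}).$$

## 6. The universal series

### 6.1 Blow-up equations

Blow up $X$, with exceptional class $e$. Replace $\Lambda,K_0,h$ by $\Lambda+\lambda e$, $K_0-e$, $h-te$. The blow-up formula says that $SW(K+ke)=SW(K)$ for odd $k$ whenever $d(K+ke)\ge0$. So the effect on (7) is to insert, inside $[U^0]$, the factor
$$B_\lambda(t)=NC^{\lambda^2}e^{\beta\lambda t-Tt^2/2}\sum_{k\text{ odd}}(-1)^{(k-1)/2}Q^{(k^2-1)/8}V^{k\lambda}e^{k\alpha t}.\tag{8}$$
The $k$-th term has order $(k-\lambda)^2/4$ in $q$. Modulo $q$, we find
$$q^{-1/4}B_0\equiv\frac{\sinh at}{a},\qquad B_1\equiv1,\qquad q^{-1/4}B_2\equiv\cosh at-m\frac{\sinh at}a.\tag{9}$$
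Let $\mathcal A\subset\mathbb K[[q]]$ be the $\mathbb Q$-algebra generated by $m$, $u$ and the Taylor coefficients in $t$ of these three series.

**Lemma 9.** *A homogeneous element $f\in\mathcal A$ of degree at most $2$ that is divisible by $q$ is zero.*

*Proof.* Fix $r\ge2$. On $S^2\times S^2$, with sphere classes $\Sigma,\Sigma'$, take $\Lambda\cdot\Sigma=2r+1$, $\Lambda\cdot\Sigma'=0$ and $K_0=0$. Blow up any number of times as above, with each $\lambda\in\{0,1,2\}$. Fix $\kappa$.

Use a product of round metrics with $\Sigma$ of unit size and $\Sigma'$ very large. Perform the connected sums with small necks and positive scalar curvature, and perturb slightly. The period point $\omega$ is then arbitrarily close to the ray of $\Sigma+\epsilon\Sigma'$, where $\epsilon>0$ is small and irrational.

There are no anti-self-dual connections of charge at most $\kappa$ once $\Sigma'$ is large enough. Otherwise their energy would tend to zero on some region $\Sigma\times(\text{unit disc})$. By [U1] we would get a flat connection there, although $w\cdot\Sigma$ is odd.

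By wall-crossing, $SW(K)$ is nonzero exactly when $d(K)\ge0$ and $0<K\cdot\omega<\Lambda\cdot\omega$. It is then $\pm1$, with a sign independent of $K$. Only finitely many $K$ qualify, uniformly for nearby $\omega$.

Write $K\cdot\Sigma=2i$ and $K\cdot\Sigma'=2j$. The conditions $d(K)\ge0$ and $K\cdot\omega>0$ force $i,j\ge1$. The condition $\ell\ge0$ gives $(2r+1-2i)j\le\kappa$. So for small $\epsilon$ the remaining inequality says $i\le r$.

Proposition 8(a) now shows that, for every $g\in\mathcal A$, the series
$$\mathcal G(g)=\sum_{i=1}^r\sum_{j\ge1}q^{(2r+1-2i)j}\,[U^{ij-1}](g_{ij}\,g)$$
contains no negative power of $m$. Here the $g_{ij}$ are homogeneous units of $\mathbb K[[q]]$ read off from (7). The map $\mathcal G$ shifts degrees by a constant depending only on $r$.

Suppose $f\ne0$. Among its monomials $U^{n_0}q^{l_0}$, take $l_0\ge1$ minimal and then $n_0$ minimal. Choose $r\ge n_0+2$, and give $U^nq^l$ the weight $n+rl$. Then $U^{n_0}q^{l_0}$ is the unique monomial of least weight in $f$. Likewise $U$ is the unique such monomial in $u-m^2$.

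For $M\ge1$, choose $0\le k<r$ and $j_0\ge1$ with $Mn_0+k=rj_0-1$. Put $g=f^M(u-m^2)^k$. Any monomial $U^{ij-1}q^l$ of $g_{ij}g$ satisfies
$$(2r+1-2i)j+l\ \ge\ \frac{ij}r+l\ \ge\ j_0+Ml_0 .$$
Equality throughout holds only for $i=r$, $j=j_0$, $l=Ml_0$. So $q^{j_0+Ml_0}$ has a nonzero coefficient in $\mathcal G(g)$.

This power of $q$ has degree at least $3M$, whereas $\mathcal G(g)$ has degree at most $2M+\text{const}$. For large $M$, a negative power of $m$ must occur. This is a contradiction. ∎

From now on put $q=1$. Lemma 9 and (9) give
$$B_0=t+\tfrac u6t^3+O(t^5),\qquad B_1=1+O(t^3),\qquad B_2=1-mt+O(t^2).\tag{10}$$

### 6.2 Solving the equations

The sum in (8) is the odd Jacobi theta series with nome $Q$, evaluated at $\lambda\log V+\alpha t$. We use the classical identities for it as identities of power series in $Q$.

By (10), the function $\Pi=-\partial_t^2\log B_0$ equals $\wp-u/3$ for the corresponding Weierstrass function $\wp$. So
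$$\Pi'^2=4\Pi^3+4u\Pi^2+k_1\Pi+k_0$$
for some $k_0,k_1$. Put $t_0=(\log V)/\alpha$. Formula (8) and the duplication formula for the Weierstrass sigma function give
$$\Pi(t_0+t)=-\partial_t^2\log B_1(t),\qquad-\Pi'(t_0+t)=\frac{B_2(2t)B_0'(0)^3}{B_1(t)^4}.$$
So $\Pi(t_0)=0$, $\Pi'(t_0)=-1$ and $\Pi''(t_0)=2m$. Therefore
$$\Pi'^2=4\Pi^3+4u\Pi^2+4m\Pi+1.\tag{11}$$
Jacobi's product formula for the discriminant becomes
$$\Delta:=16m^2u^2-64m^3-16u^3+72mu-27=(2\alpha)^{12}Q\prod_{k\ge1}(1-Q^k)^{24}.\tag{12}$$

**From now on all series are evaluated at $U=0$**, so $Q=0$. Then $\Pi=T+\alpha^2/\sinh^2\alpha t$, and the cubic in (11) is $4(\Pi-T)^2(\Pi-T+\alpha^2)$. Comparing coefficients gives
$$m=T^2-\frac1{2T},\qquad\alpha^2=T+\frac1{4T^2},\qquad u=\frac1{4T^2}-2T.\tag{13}$$

The equations $B_0'(0)=1$ and $B_1=1+O(t^3)$ give
$$N=\frac1{2\alpha},\qquad CV^{\pm1}=-\beta\pm\alpha,\qquad C^2=\beta^2-\alpha^2=-T,\qquad\beta=\frac1{2T}.\tag{14}$$
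The last sign is fixed by $\beta\sim-m$.

Thus $T$ is a root of $\phi(T)=T^3-mT-\frac12$, and $\phi'(T)=2T\alpha^2$. Since $T=O(1/m)$, it is the root $T_1\sim-1/2m$. The other roots are $T_{2,3}\sim\pm\sqrt m$. Write $\operatorname{Tr}$ for the sum over the three roots.

**Lemma 10.** $R=1/(2\alpha T^2)$.

*Proof.* On K3 take $K_0=0$ and $\Lambda$ primitive with $\Lambda^2=2k\ge0$. Then $G(1)=\pm R^2T^{-k}$. By Proposition 8(b), this is a polynomial plus $O(m^{-(k+5)/2})$.

The candidate $R_*=1/(2\alpha T^2)$ has the same property. Indeed, $R_*^2T^{-k}=T^{-k-3}/2\phi'(T)$ has polynomial trace by Euler's lemma, since $T^{-1}=2T^2-2m$. Its values at $T_{2,3}$ are $O(m^{-(k+5)/2})$.

Both $R^2$ and $R_*^2$ lie in $4m^2(1+m^{-3}\mathbb Q[[m^{-3}]])$. Suppose their difference has leading power $m^{2-3l}$ with $l\ge1$. Taking $k=3l-3$ produces a nonzero term in $m^{-1}$, a contradiction. So $R^2=R_*^2$, and both $R$ and $R_*$ begin with $2m$. ∎

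## 7. Proofs of the theorems

### Proof of Theorem A

First suppose that $w$ is odd on a spherical class. Extend $G$ linearly over $\mathbb R[m]$. Put $\Gamma(z)=G(\Delta^rz)$, with $u=-x$ in the polynomial $\Delta$.

By (12), inserting $\Delta^r$ in (7) kills the terms with $d(K)<2r$ and evaluates the others at $U=0$. By (14) and Lemma 10,
$$\Gamma(e^{h+px})=\frac{(2\alpha)^{12r-c}}{T^{2\chi_h}}\sum_{d(K)=2r}\varepsilon(K)SW(K)\,\frac{(-T)^{(K\cdot\Lambda-\Lambda^2)/2}}{(\alpha-\beta)^{K\cdot\Lambda}}\,e^{\alpha K\cdot h+\beta\Lambda\cdot h+Th^2/2-up}.\tag{15}$$

**Rationality.** We have $\varepsilon(-K)SW(-K)=(-1)^c\varepsilon(K)SW(K)$ and $(\alpha-\beta)(-\alpha-\beta)=-T$. So (15) is invariant under $\alpha\mapsto-\alpha$. Hence
$$\alpha^{2M}\Gamma(z)\in\mathbb R[T^{\pm1}],\qquad M=|c|,$$
for all $z$ and $\Lambda$. The discriminant of $\phi$ is a constant multiple of $16m^3-27$. Therefore
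$$\operatorname{Tr}\Gamma(z)\in(16m^3-27)^{-M}\,\mathbb R[m].\tag{16}$$
The exponent $M$ does not depend on $\Lambda$.

Take $z=x^kh^l/l!$, of degree $\delta=l+2k$, and put $n_*=n(\delta)-3r$. Since $b^+>0$, we can choose $\Lambda\equiv w+w_2(X)$ with $\Lambda^2$ so large that $n_*>3M$.

**The first root.** Each monomial $m^ix^j$ of $\Delta$ has $i+j/2\le3$, with equality only for $16m^2x^2-64m^3$. Also $n(\delta+2)=n(\delta)-\frac12$. So Proposition 8(b) gives
$$\Gamma(z)|_{T_1}=\text{polynomial}-\tfrac12\,16^rD^w\big((x^2-4)^rz\big)\,m^{-n_*}+o(m^{-n_*}).\tag{17}$$

**The other roots.** As $T\to\infty$, we have $\alpha\sim T^{1/2}$, $\beta\to0$ and $-u\sim2T$. Since $K_0=w-\Lambda$ is characteristic,
$$\varepsilon(K)(-1)^{(K\cdot\Lambda-\Lambda^2)/2}=(-1)^{(w^2+K\cdot w)/2}.$$
Write $[\ \cdot\ ]_l$ for the part of degree $l$ in $h$. Then (15) gives
$$\Gamma(z)=2^{12r-c+k}\big[e^{h^2/2}S^w_r(h)\big]_l\,T^{-2n_*}+o(T^{-2n_*}).\tag{18}$$

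**The trace.** By (17) and (18), the non-polynomial part of $\operatorname{Tr}\Gamma(z)$ is $O(m^{-n_*})$. By (16) it is a proper fraction whose denominator has degree at most $3M<n_*$. So it is zero:
$$\operatorname{Tr}\Gamma(z)\in\mathbb R[m].\tag{19}$$

The number $n_*$ is an integer exactly when $\delta\equiv-w^2-3\chi_h\pmod4$. In that case, the coefficient of $m^{-n_*}$ in (19) gives
$$D^w\big((x^2-4)^rx^kh^l/l!\big)=2^{2-c+8r+k}\big[e^{h^2/2}S^w_r(h)\big]_l .$$
In the other degrees the left side is zero by definition.

Comparing $k$ with $k+2$ proves the first assertion of Theorem A. The cases $k=0,1$ prove the second, because $S^w_r$ has parity $(-1)^{\chi_h+w^2}$.

For arbitrary $w$, apply this to $\tilde X=X\#\overline{\mathbb{CP}}{}^2$ with the class $w+e$, and use $D^w_X(z)=D^{w+e}_{\tilde X}(ze)$. The number $c$ increases by one, and
$$S^{w+e}_{r,\tilde X}(h+te)=2\sinh t\cdot S^w_{r,X}(h).$$
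The coefficient of $t$ gives the theorem for $X$. ∎

### Proof of Theorem B

The lattice determines $\chi_h$ and $c$. If the functions $SW$ agree, they also agree on the blow-ups. Then (7) and Proposition 8(b), with $\Lambda^2$ large, show that the Donaldson invariants agree.

Conversely, the proof of Theorem A is linear in the pair $(D,SW)$. So it applies to $(D_X-D_{X'},\,SW_X-SW_{X'})$. If the second difference is nonzero, let $2r$ be the largest value of $d(K)$ on its support. Its series $S^w_r$ is then nonzero, so the first difference is nonzero too. ∎

### Proof of Theorem C

Blowing up increases both $c$ and the order of vanishing by one. So we may assume that $X$ is a blow-up. Fix the characteristic class $K_0$, and put
$$\mathcal S(h)=S_r^{K_0}(h)=\sum_{d(K)=2r}\varepsilon(K)SW(K)e^{K\cdot h}.$$
For $z$ of bounded degree, (19) holds for $z$, $xz$ and $x^2z$ whenever $\Lambda^2$ is large and $K_0+\Lambda$ is odd on $e$. Such $\Lambda$ are Zariski dense.

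The minimal polynomial of $u$ over $\mathbb R[m]$ is $-\Delta/16$. By (13), $\partial_u\Delta=-64T^2\alpha^6$. Euler's description of the dual basis for the trace form therefore gives
$$T^2\alpha^6\,\Gamma(z)\in\mathbb R[m,u].$$

At a point $T_*$ with $4T_*^3=-1$, the function $\alpha^2$ is a local coordinate. Both $dm/dT=2\alpha^2$ and $du/dT=-2\alpha^2/T$ vanish there. So the expansion of $T^2\alpha^6\Gamma(z)$ at $T_*$ has no negative powers of $\alpha$ and no term in $\alpha^2$.

Near $T_*$, choose the branch of $C=\sqrt{-T}$ for which $V=(\alpha-\beta)/C$ tends to $1$. Then $\log V$ is odd in $\alpha$. Up to a constant, $T^2\alpha^6\Gamma(e^h)$ equals
$$T^{2-2\chi_h}\,\alpha^{6+12r-c}\,C^{-\Lambda^2}e^{\beta\Lambda\cdot h+Th^2/2}\,\mathcal S(\alpha h-\Lambda\log V).$$

Let $\mathcal S_k$ be the lowest nonzero homogeneous part of $\mathcal S$. By parity, $j=k+6+12r-c$ is even. Divide the last expression by the value of $C^{-\Lambda^2}e^{\beta\Lambda\cdot h+Th^2/2}$ at $T_*$. The result has the form
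$$\alpha^j(\Omega_0+\alpha^2\Omega_1+\cdots),$$
where $\Omega_0$ and $\Omega_1$ are polynomials in $(h,\Lambda)$. By Zariski density, the vanishing conditions on them also hold at $\Lambda=0$.

At $\Lambda=0$, the polynomial $\Omega_0$ is a nonzero multiple of $\mathcal S_k$. This excludes $j<0$ and $j=2$. The degree-$k$ part of $\Omega_1$ is a nonzero multiple of $(2-2\chi_h)\mathcal S_k$. Since $\chi_h\ge2$, this excludes $j=0$. Thus $j\ge4$, that is, $k\ge c-12r-2$. ∎

## References

- [AP] C. Allday, V. Puppe, *Cohomological Methods in Transformation Groups*, Cambridge, 1993.
- [B] S. Bauer, A stable cohomotopy refinement of Seiberg–Witten invariants II, *Invent. Math.* 155 (2004).
- [D] S. Donaldson, The orientation of Yang–Mills moduli spaces and 4-manifold topology, *J. Differential Geom.* 26 (1987).
- [EGL] G. Ellingsrud, L. Göttsche, M. Lehn, On the cobordism class of the Hilbert scheme of a surface, *J. Algebraic Geom.* 10 (2001).
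- [F] P. Feehan, Generic metrics, irreducible rank-one PU(2) monopoles, and transversality, *Comm. Anal. Geom.* 8 (2000).
- [FL1] P. Feehan, T. Leness, PU(2) monopoles I, *J. Differential Geom.* 49 (1998).
- [FL2] P. Feehan, T. Leness, PU(2) monopoles and links of top-level Seiberg–Witten moduli spaces, arXiv:math/0007190.
- [FL3] P. Feehan, T. Leness, PU(2) monopoles II, arXiv:dg-ga/9712005.
- [FL4] P. Feehan, T. Leness, An SO(3)-monopole cobordism formula relating Donaldson and Seiberg–Witten invariants, *Mem. Amer. Math. Soc.* 256 (2018).
- [FL5] P. Feehan, T. Leness, The SO(3) monopole cobordism and superconformal simple type, *Adv. Math.* (2019), arXiv:1408.5307.
- [FL6] P. Feehan, T. Leness, Superconformal simple type and Witten's conjecture, *Adv. Math.* (2019), arXiv:1408.5085.
- [FS] R. Fintushel, R. Stern, Rational blowdowns of smooth 4-manifolds, *J. Differential Geom.* 46 (1997).
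- [GNY] L. Göttsche, H. Nakajima, K. Yoshioka, Donaldson = Seiberg–Witten from Mochizuki's formula and instanton counting, arXiv:1001.5024.
- [KM] P. Kronheimer, T. Mrowka, Embedded surfaces and the structure of Donaldson's polynomial invariants, *J. Differential Geom.* 41 (1995).
- [MMP] M. Mariño, G. Moore, G. Peradze, Superconformal invariance and the geography of four-manifolds, *Comm. Math. Phys.* 205 (1999).
- [Mo] T. Mochizuki, *Donaldson Type Invariants for Algebraic Surfaces*, Lecture Notes in Math. 1972, 2009.
- [MW] G. Moore, E. Witten, Integration over the u-plane in Donaldson theory, arXiv:hep-th/9709193.
- [N] L. Nicolaescu, *Notes on Seiberg–Witten Theory*, AMS, 2000.
- [NY] H. Nakajima, K. Yoshioka, Instanton counting on blowup I, *Invent. Math.* 162 (2005).
- [P] J. Pardon, An algebraic approach to virtual fundamental cycles on moduli spaces of pseudo-holomorphic curves, *Geom. Topol.* 20 (2016).
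- [PT] V. Pidstrigatch, A. Tyurin, Localisation of the Donaldson's invariants along Seiberg–Witten classes, arXiv:dg-ga/9507004.
- [U1] K. Uhlenbeck, Connections with $L^p$ bounds on curvature, *Comm. Math. Phys.* 83 (1982).
- [U2] K. Uhlenbeck, The Chern classes of Sobolev connections, *Comm. Math. Phys.* 101 (1985).
- [VW] J. Vink, U.-J. Wiese, Gauge fixing on the lattice without ambiguity, *Phys. Lett. B* 289 (1992).
- [W] E. Witten, Monopoles and four-manifolds, *Math. Res. Lett.* 1 (1994).
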